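\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}_2}
\newcommand{\bet}{\beta_1^{(2)}}

\begin{document}
\title{On the II$_1$ Factors of Groups with Positive First $L^2$-Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Stallings' theorem for group factors: if $G$ is a finitely presented ICC group with $\bet(G)>0$, then $L(G)\cong L(G)*L(\mathbb F_\infty)$. The same holds for finitely generated ICC groups with $\bet>0$ that are linear in characteristic zero or locally indicable. The group itself need not split. The main step is the construction of automorphisms of $L(G)*L(\mathbb F_\infty)$ that barely move a given finite subset of $L(G)$, yet carry some other element of $L(G)$ close to a free generator. Together with earlier results, this shows that the factor of a finitely presented sofic ICC group is a free product of two diffuse algebras exactly when $\bet(G)>0$.
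\end{abstract}
\maketitle

\section{Introduction.}

Let $G$ be an infinite group with a finite symmetric generating set $\Sigma$. A cocycle $c:G\to\ell^2(G)$, $c(gk)=c(g)+gc(k)$, is determined by its restriction to $\Sigma$. Each relation among the generators imposes on this restriction one linear equation with coefficients in $\mathbb ZG$. The cocycles thus form a Hilbert $L(G)$-module $Z^1\subset\ell^2(G)^\Sigma$. The inner cocycles span a submodule of dimension $1$, and
\[
\dim_{L(G)}Z^1=1+\bet(G).
\]

By Stallings' theorem \cite{St}, a non-inner cocycle with values in $\mathbb CG$ forces $G$ to split over a finite subgroup. Square-summable cocycles force no splitting: there are groups with $\bet(G)>0$ and property FA (see \S\ref{sec:FA}). Nevertheless, when $G$ is ICC and $\bet(G)>0$, the factor $L(G)$ resembles a free product. Peterson \cite{Pe} showed that it is prime and does not have property Gamma. Dabrowski and Ioana \cite{DI} studied factors with unbounded derivations into the coarse bimodule, and remarked that they knew no factor satisfying their algebraic hypothesis that is not essentially a free product. Very recently, Shlyakhtenko \cite{ShB} showed that for finitely presented $G$ the inclusion $L(G)\subset L(G)*L(\mathbb F_\infty)$ can be deformed through embeddings. He deduced that $L(G)$ is not strongly $1$-bounded, provided that it is Connes embeddable.

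This leaves the question of whether $L(G)$ actually is a free product. The positive answers known to us start from a decomposition of the group, as for surface groups \cite{ShF} and limit groups \cite{Lim}. Our main technical result, Theorem \ref{thm:main}, gives a positive answer assuming only the following finiteness condition:
\begin{quote}
(F)\quad $Z^1$ is the solution set of finitely many of the equations above.
\end{quote}

\begin{thm}\label{thm:intro}
Let $G$ be a finitely generated ICC group with $\bet(G)>0$, and assume one of the following:
\begin{enumerate}
\item $G$ is finitely presented;
\item $G$ is a subgroup of $GL_n(\mathbb C)$ for some $n$;
\item $G$ is locally indicable.
\end{enumerate}
Then $L(G)\cong L(G)*L(\mathbb F_\infty)$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:main} it is enough to check (F), which is clear in case (1). For a locally indicable group, the kernel of every matrix over the integral group ring has integer dimension \cite{JL}. By \cite{FL} the same is true for subgroups of a torsion-free congruence subgroup of $GL_n(\mathbb Z_p)$, and in case (2) some finite index subgroup of $G$ is of this kind. So in cases (2) and (3) there is a $d$ such that all these dimensions, computed for $G$, lie in $\frac1d\mathbb Z$. If we impose the relations one at a time, the decreasing sequence of solution sets must therefore stabilize.
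\end{proof}

\begin{cor}\label{cor:iff}
For an infinite finitely presented sofic ICC group $G$, the following are equivalent:
\begin{enumerate}
\item $\bet(G)>0$;
\item $L(G)\cong L(G)*L(\mathbb F_\infty)$;
\item $L(G)$ is a free product of two diffuse tracial von Neumann algebras.
\end{enumerate}
\end{cor}
\begin{proof}
Only (3)$\Rightarrow$(1) remains. Since $G$ is sofic, $L(G)$ is Connes embeddable, and a free product of two diffuse Connes embeddable algebras is not strongly $1$-bounded \cite{Ju,Ha}. On the other hand, a finitely presented sofic group with $\bet(G)=0$ has a strongly $1$-bounded von Neumann algebra \cite{Sh21}.
\end{proof}

The implication (3)$\Rightarrow$(1) fails without finite presentation \cite[Theorem B]{ShB}. We have not been able to decide whether (1)$\Rightarrow$(2) holds for groups that do not satisfy (F).

\subsection{Where the argument comes from.}
The method is that of \cite{ShF}. One composes many automorphisms of size $m^{-1/2}$, so that the generators stay almost fixed while long words change completely, and then passes to a limit by Baire category. OpenAI's proof that the free group factors are isomorphic \cite{OAI} absorbs a free generator using a cocycle that is small on the generators and large on one word. A general approximation criterion of this type is in \cite{ShS}. Our proof does not use the theorem of \cite{OAI}, and recovers it for $G=\mathbb F_2$.

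Lemmas \ref{lem:tame} and \ref{lem:strong} are due to Shlyakhtenko \cite[\S\S2--3]{ShB}, following work of Dabrowski \cite{Da}. Since \cite{ShB} is a recent preprint, we include proofs of the versions we need. The iteration in Lemma \ref{lem:corners} is Popa's \cite{Po}. Rotating the noise so that a martingale with almost scalar covariance becomes almost Gaussian is a classical device; see for instance \cite{EMZ}. What is new here is the extension of Shlyakhtenko's embeddings to automorphisms, and the absorption argument of \S\S\ref{sec:words}--\ref{sec:verify}.

\subsection{Outline of the construction.}
Put $M=L(G)$. Propositions \ref{prop:baire} and \ref{prop:one} reduce the theorem to finding an automorphism $\alpha$ of $M*L(\mathbb F_\infty)$ that is close to the identity on a finite subset of $M$, and such that $\alpha(M)$ almost contains one free semicircular generator.

A suitable cocycle $c$ yields automorphisms $\theta_t$ that move $g\in G$ by about $\sqrt t\,\|c(g)\|_2$. Suppose that $\|c(w)\|_2^2=\lambda$ is huge, and compose many free copies of $\theta_t$ for a total time $L/\lambda$. The generators hardly move, while $w+w^{-1}$ turns into a martingale in the new free variables. If the increments of this martingale had scalar covariance, a rotation of the free variables at each step would make it a semicircular generator.

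This cannot be arranged in general: the map $c\mapsto c(w)$ is large only on a submodule of dimension at most $\bet(G)$, which may be tiny. Instead we cut $w+w^{-1}$ into small corners, on which the covariance is almost scalar (Lemma \ref{lem:corners}). We absorb one corner at a time, with a different word for each, and reassemble the corners into a single generator. The main estimate is Lemma \ref{lem:block}.

\section{Free absorption.}

Let $M$ be a II$_1$ factor with separable predual. Let $N\cong L(\mathbb F_\infty)$ be generated by free standard semicircular elements $s_0,s_1,\dots$, and put $\wM=M*N$. For a finite set $F\subset M$, call $\alpha\in\operatorname{Aut}(\wM)$ \emph{$(F,\epsilon)$-small} if $\|\alpha(x)-x\|_2<\epsilon$ for all $x\in F$. These errors add under composition. We write $\dist$ for distance in $\|\cdot\|_2$.

Dividing the generators into $l$ infinite sets gives $N=N_1*\cdots*N_l$, where $N_i$ is a copy of $N$ with generators $s_0^{(i)},s_1^{(i)},\dots$. Any automorphism of $\wM$ can be copied to $M*N_i$ and extended by the identity on the other $N_j$. We say that the result acts \emph{in slot $i$}.

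\begin{prop}\label{prop:baire}
Suppose that for all finite $F\subset M$, $Y\subset\wM$ and all $\epsilon>0$ there is an $(F,\epsilon)$-small automorphism $\alpha$ with $\dist(y,\alpha(M))<\epsilon$ for $y\in Y$. Then the inclusion $M\subset\wM$ is a pointwise $\|\cdot\|_2$-limit of isomorphisms of $M$ onto $\wM$.
\end{prop}
\begin{proof}
The unital embeddings $M\to\wM$ form a Polish space under pointwise $\|\cdot\|_2$-convergence. Let $X$ be the closure of $\{\alpha|_M:\alpha\in\operatorname{Aut}(\wM)\}$ in this space. Choose a $\|\cdot\|_2$-dense sequence $(y_j)$ in $\wM$ and let
\[
O_n=\{\theta\in X:\dist(y_j,\theta(M))<1/n\text{ for all }j\le n\}.
\]
This set is open. Given $\alpha_0\in\operatorname{Aut}(\wM)$, apply the hypothesis to $Y=\{\alpha_0^{-1}(y_j):j\le n\}$. The resulting maps $\alpha_0\alpha|_M$ lie in $O_n$ and come arbitrarily close to $\alpha_0|_M$, so $O_n$ is dense. By Baire's theorem $\bigcap_nO_n$ is dense in $X$, and each of its elements is onto.
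\end{proof}

\begin{prop}\label{prop:one}
Suppose that for every finite $F\subset M$ and every $\epsilon>0$ there is an $(F,\epsilon)$-small automorphism $\alpha$ with $\dist(s_0,\alpha(M))<\epsilon$. Then the conclusion of Proposition \ref{prop:baire} holds.
\end{prop}
\begin{proof}
Fix $l$, and split $N$ so that $s_0^{(i)}=s_{i-1}$ for $1\le i\le l$. Choose successively $\alpha_i$ in slot $i$ and $x_i\in M$, so that $\alpha_i$ is $(F\cup\{x_1,\dots,x_{i-1}\},\epsilon)$-small and $\|\alpha_i(x_i)-s_{i-1}\|_2<\epsilon$. Then $\alpha=\alpha_1\cdots\alpha_l$ is $(F,l\epsilon)$-small. Since $\alpha_1,\dots,\alpha_{i-1}$ fix $s_{i-1}$, we also have $\|\alpha(x_i)-s_{i-1}\|_2<l\epsilon$.

Thus each $x\in F\cup\{s_0,\dots,s_{l-1}\}$ is within $l\epsilon$ of $E_{\alpha(M)}(x)$, whose operator norm is at most $\|x\|$. Any fixed polynomial in these elements is therefore within $O(\epsilon)$ of $\alpha(M)$. As $F$ and $l$ vary, such polynomials are dense in $L^2(\wM)$, so Proposition \ref{prop:baire} applies.
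\end{proof}

\section{The case of a group factor.}

From now on $G$ is a finitely generated ICC group that satisfies (F) and has $\bet(G)>0$, and $M=L(G)$ has canonical unitaries $u_g$. Such a group is not amenable, and it is not inner amenable \cite{CSU}. The second statement means that conjugation by $G$ has no almost invariant unit vectors in $L^2(M)\ominus\mathbb C$.

Let $\cM=M\bar\otimes M^{\op}$, and put $(a\otimes b^{\op})\#z=azb$. By freeness, $(X_j)\mapsto\sum_jX_j\#s_j$ extends to an isometry of $L^2(\cM)^{\oplus\infty}$ into $L^2(\wM)$. We have $(X\#s_j)^*=X^\dagger\#s_j$, where $\dagger$ is the conjugate-linear $*$-automorphism $a\otimes b^{\op}\mapsto b^*\otimes(a^*)^{\op}$. Call $X$ \emph{real} if $X^\dagger=X$. Let $\Delta:M\to\cM$ be the trace-preserving embedding $\Delta(u_g)=u_g\otimes(u_g^*)^{\op}$.

\subsection{Tame cocycles.}
Let $\Phi$ be the convex cone of functions $\varphi(k)=\|\pi(k)\zeta-\zeta\|^2$, where $\pi$ is an orthogonal representation of $G$ and $\zeta$ is a vector. A cocycle $c:G\to M\subset\ell^2(G)$ is \emph{tame} if its Fourier coefficients $c(g)_k$ are real numbers and there is a $K$ with
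\begin{equation}\label{eq:tame}
\sum_{g\in\Sigma}\sum_{k\in G}c(g)_k^2\,\varphi(k)\le K\sum_{g\in\Sigma}\varphi(g)\qquad(\varphi\in\Phi).
\end{equation}

\begin{lem}[Shlyakhtenko]\label{lem:tame}
There is a tame cocycle that is not inner.
\end{lem}
\begin{proof}
Put $d=|\Sigma|$ and $\beta=\bet(G)$. Write $Z^1=\ker\mathcal J$ for a finite matrix $\mathcal J$ over $\mathbb ZG$, whose entries are supported in a finite set $Y\ni e$. Let $P\in M_d(M)$ be the projection onto $Z^1$, so that $\Tr P=1+\beta$ for the non-normalized trace. Let $\mathscr C$ be the weakly compact convex set of $X\in M_d(M)$ with real Fourier coefficients, $0\le X\le P$ and $\Tr X\ge1+\beta/2$. Let $\mu_X(k)$ be the sum of the squares of the $k$-th coefficients of the entries of $X$. Fix $\epsilon>0$ with $d\sqrt\epsilon\sum_{k\in Y}|k|\le\beta/2$, where $|k|$ is the word length.

Let $\varphi\in\Phi$, normalized so that $\sum_{g\in\Sigma}\varphi(g)=\epsilon$; then $\varphi(k)\le\epsilon|k|^2$. Let $G\curvearrowright\Omega$ be the Gaussian action of $\pi$, with Gaussian process $W$, and put $f=\exp(W(\zeta)-\|\zeta\|^2)$. Then $\int f\cdot kf=e^{-\varphi(k)/2}$. In the semifinite algebra $L^\infty(\Omega\times\mathbb R_+)\rtimes G$, let $p$ be the indicator of $\{(\omega,x):x\le f(\omega)^2\}$. It has trace $1$, and $q_k=\Tr(pu_kpu_k^*)=\int\min(f^2,kf^2)$ satisfies
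\[
q_k\le e^{-\varphi(k)/2},\qquad 1-q_k=\tfrac12\|f^2-kf^2\|_1\le\|f-kf\|_2\le\sqrt{\varphi(k)}.
\]
Regard $p$ as a diagonal matrix. Put $E=P\wedge p$, and define $X\in M_d(M)$ by $\Tr(Xa)=\Tr(Ea)$ for $a\in M_d(M)$. Since $\Tr(pa)=\Tr(a)$, we get $0\le X\le P$. The coefficients of $X$ are real because complex conjugation fixes $P$ and $p$.

Let $R$ and $R'$ be the range projections of $\mathcal J$ and $\mathcal Jp$. They are equivalent to $1-P$ and $p-E$, so $\Tr(P-X)=\Tr R'-\Tr R$. Moreover, $R'$ lies below both $R$ and $p'=\bigvee_{k\in Y}u_kpu_k^*$. Hence
\[
\Tr R'\le\Tr(Rp'R)\le\Tr(R)\Big(1+\sum_{k\in Y}(1-q_k)\Big)\le\Tr R+\beta/2,
\]
and $X\in\mathscr C$. The vectors $pu_kp$ are orthogonal, of squared norm $q_k$, and their inner products with the entries of $E$ are the coefficients of $X$. Bessel's inequality gives $\sum_k\mu_X(k)/q_k\le\Tr E\le d$. Since $\varphi(k)\le2/q_k$, we obtain, with $K=2d/\epsilon$,
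\[
\sum_k\mu_X(k)\varphi(k)\le K\sum_{g\in\Sigma}\varphi(g).
\]
Both sides are linear in $\varphi$, and the left side is convex and weakly lower semicontinuous in $X$. By the minimax theorem, one $X\in\mathscr C$ works for all $\varphi\in\Phi$. Its columns are tame cocycles. They generate a module of dimension at least $\Tr X>1$, so one of them is not inner.
\end{proof}

Fix such a cocycle $c$. Put $\psi(g)=\|c(g)\|_2^2$, and let $T_t$ be the multiplier $T_t(u_g)=e^{-t\psi(g)/2}u_g$ on $M$.

\subsection{A class of automorphisms.}
We use free stochastic calculus as in \cite{BS}. Fix $t>0$. Let $\cW$ be generated by a free Brownian motion $B_r(\xi)$, $0\le r\le t$, indexed by $\xi\in\ell^2_{\mathbb R}(G)$. Let $V_g(r)$ be the unitary solution of
\[
dV_g=i\,dB(c(g))\,V_g-\tfrac12\psi(g)V_g\,dr,\qquad V_g(0)=1.
\]
Iterating this equation gives, for $a\le b$,
\begin{equation}\label{eq:chaos}
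V_g(b)V_g(a)^*=e^{-(b-a)\psi(g)/2}\sum_{n\ge0}i^n\int_{b>r_1>\dots>r_n>a}dB_{r_1}(c(g))\cdots dB_{r_n}(c(g)).
\end{equation}

\begin{lem}[Shlyakhtenko]\label{lem:strong}
There is a trace-preserving action $\sigma$ of $G$ on $\cW$ with
\[
\sigma_g(B_r(\xi))=\int_0^rV_g^*\,dB(u_g\xi)\,V_g,\qquad V_{gk}=V_g\,\sigma_g(V_k).
\]
Moreover, $\cW\rtimes_\sigma G=M*W^*(B_r(\delta_e):r\le t)$.
\end{lem}
\begin{proof}
Conjugating an increment by a unitary from the past does not change its joint law with the past. Hence the first formula defines a trace-preserving endomorphism $\sigma_g$. By It\^o's formula and the cocycle identity, $V_g^*V_{gk}$ solves the image under $\sigma_g$ of the equation for $V_k$. This gives the second formula, and then $\sigma_g\sigma_k=\sigma_{gk}$.

For the same reason, the processes $B^k_r=\sigma_k(B_r(\delta_e))$, $k\in G$, are freely independent free Brownian motions whose increments are free from the past. Let $\cB_r$ be the algebra they generate up to time $r$. Since $G$ permutes them by translation, $\cB_t\rtimes G$ is the free product in the statement. It remains to prove $\cB_t=\cW$.

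Put $\varphi_r(g)=\dist(V_g(r),\cB_r)^2$. Then $2\varphi_r\in\Phi$: let $G$ act by $\operatorname{Ad}V_g(r)\circ\sigma_g$ on $L^2\langle\cW,e_{\cB_r}\rangle$, and take $\zeta=e_{\cB_r}$. Since $dB(\delta_k)=V_k\,dB^k\,V_k^*$, we have
\[
V_g(r)=e^{-r\psi(g)/2}+i\sum_kc(g)_k\int_0^re^{-(r-v)\psi(g)/2}\,V_k(v)\,dB^k_v\,\sigma_k(V_{k^{-1}g}(v)).
\]
Replace the two unitaries in the integrand by their expectations onto $\cB_v$. The result lies in $L^2(\cB_r)$, so the It\^o isometry gives
\[
\varphi_r(g)\le\int_0^r\sum_kc(g)_k^2\,\big(\varphi_v(k)+\varphi_v(k^{-1}g)\big)\,dv.
\]
Sum over $g\in\Sigma$. The two terms contribute equally, because $\varphi_v$ and $\Sigma$ are symmetric and $c(g^{-1})_{g^{-1}k}=-c(g)_k$. By \eqref{eq:tame}, $D(r)=\sum_{g\in\Sigma}\varphi_r(g)$ satisfies $D(r)\le2K\int_0^rD$. Gronwall's inequality gives $D=0$. So $V_g(r)\in\cB_r$ for $g\in\Sigma$, and then for all $g\in G$. Finally, $B_r(\delta_k)=\int_0^rV_k\,dB^k\,V_k^*\in\cB_r$.
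\end{proof}

The map $u_g\mapsto V_g(t)u_g$ is the embedding constructed in \cite{ShB}. Reversing time shows that it extends to an automorphism.

\begin{lem}\label{lem:theta}
There are automorphisms $\theta_t$ of $\wM$, $t>0$, such that $E_M\theta_t(x)=T_t(x)$ for $x\in M$, and for every $g\in G$,
\[
\big\|\theta_t(u_g)-u_g-i\sqrt t\,\big(\Delta(c(g))\#s_1\big)u_g\big\|_2=o(\sqrt t)\qquad(t\to0).
\]
\end{lem}
\begin{proof}
Let $\rho$ be the automorphism of $\cW$ given by $\rho(B_r(\xi))=B_{t-r}(\xi)-B_t(\xi)$. In an $n$-fold integral, $\rho$ reverses the order of the times and contributes the sign $(-1)^n$. So \eqref{eq:chaos} gives
\[
\rho(V_g(r))=\big(V_g(t)V_g(t-r)^*\big)^*=V_g(t-r)V_g(t)^*.
\]

The integral defining $\sigma_g$ is a limit of Riemann sums with $V_g$ evaluated at left endpoints. Right endpoints give the same limit. Indeed, let $X$ be the increment of $B(u_g\xi)$ on $[a,b]$, and let $U=V_g(b)V_g(a)^*$. The two choices differ on this interval by $V_g(a)^*(U^*XU-X)V_g(a)$. The element $U^*XU-X$ has trace zero, is free from the past at time $a$, and has $L^2$-norm at most $2\|X\|\,\|U-1\|_2=O(b-a)$. These differences are thus orthogonal, and their sum tends to zero with the mesh.

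Applying $\rho$ to the left endpoint sums on $[0,r]$ produces right endpoint sums on $[t-r,t]$. Therefore
\[
\rho\sigma_g(B_r(\xi))=-V_g(t)\Big(\int_{t-r}^tV_g^*\,dB(u_g\xi)\,V_g\Big)V_g(t)^*=V_g(t)\,\sigma_g\rho(B_r(\xi))\,V_g(t)^*.
\]
Thus $\rho\sigma_g=\operatorname{Ad}V_g(t)\circ\sigma_g\rho$. Together with $V_{gk}=V_g\sigma_g(V_k)$, this shows that $\rho$ extends to a trace-preserving endomorphism $\theta_t$ of $\cW\rtimes G$ with $\theta_t(u_g)=V_g(t)u_g$. Its range contains $\cW$ and every $u_g$, so it is onto.

Extend the constant function $t^{-1/2}$ to an orthonormal basis of $L^2_{\mathbb R}[0,t]$. By Lemma \ref{lem:strong}, this identifies $\cW\rtimes G$ with $\wM$, fixing $M$ and sending $t^{-1/2}B_t(\delta_e)$ to $s_1$. We have $E_M\theta_t(u_g)=\tau(V_g(t))u_g=T_t(u_g)$.

By \eqref{eq:chaos}, $V_g(t)=1+iB_t(c(g))+O(t)$ in $L^2$. For each fixed $k$, the It\^o isometry gives $\|B_t^k-B_t(\delta_k)\|_2=O(t)$. Both $(B_t^k)_k$ and $(B_t(\delta_k))_k$ are orthogonal families of vectors of norm $\sqrt t$. Truncating $c(g)$, we see that $B_t(c(g))$ is within $o(\sqrt t)$ of $\sum_kc(g)_kB_t^k=\sqrt t\,\Delta(c(g))\#s_1$.
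\end{proof}

We also need automorphisms that fix $M$ and rotate the free generators.

\begin{lem}\label{lem:rotate}
Let $Z_1,\dots,Z_l\in\cM$ be real. There is a unitary $U\in M_{l+1}(\cM)$ with
\[
(0,Z_1,\dots,Z_l)\,U=\Big(\big(\textstyle\sum_jZ_jZ_j^*\big)^{1/2},0,\dots,0\Big),
\]
and an automorphism $\gamma$ of $\wM$ fixing $M$ pointwise, such that for every row $X=(X_0,\dots,X_l)$ over $\cM$,
\[
\gamma\Big(\sum_jX_j\#s_j\Big)=\sum_j(XU)_j\#s_j.
\]
\end{lem}
\begin{proof}
Write the row $Z=(Z_1,\dots,Z_l)$ in polar form, $Z=(ZZ^*)^{1/2}v$, and put
\[
U=\begin{pmatrix}1-vv^*&v\\ v^*&1-v^*v\end{pmatrix}.
\]
This is a self-adjoint unitary satisfying the first formula. Its entries are real, since $\dagger$ preserves polar decompositions.

The space $L^2(\wM)$ is the full Fock space over the $M$-bimodule $L^2(\cM)^{\oplus\infty}$, see \cite{Sh99}. The element $\sum X_j\#s_j$ acts on it as $\ell(X)+\ell(X^\dagger)^*$, where $\ell$ denotes the creation operator. This holds by definition for algebraic tensors. It follows for all $X$ by Kaplansky density, since $\|\ell(X)\|\le\|X\|$. Now $X\mapsto XU$, extended by the identity on the other coordinates, is a unitary bimodule map commuting with $\dagger$. Its second quantization commutes with $M$ and conjugates $\ell(X)$ to $\ell(XU)$, so it implements $\gamma$.
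\end{proof}

\subsection{Choosing the words and the corners.}\label{sec:words}

\begin{lem}\label{lem:words}
There are self-adjoint $y_n\in M$, numbers $\lambda_n\to\infty$ and real $Z_n\in\cM$ such that
\[
\|y_n\|\le2,\qquad\|y_n\|_2=\|Z_n\|_2=1,\qquad\sup_n\|Z_n\|_4<\infty,\qquad T_t(y_n)=e^{-t\lambda_n/2}y_n,
\]
and, for each fixed $n$,
\begin{equation}\label{eq:expand}
\big\|\theta_t(y_n)-e^{-t\lambda_n/2}y_n-\sqrt{t\lambda_n}\,Z_n\#s_1\big\|_2=o(\sqrt t)\qquad(t\to0).
\end{equation}
\end{lem}
\begin{proof}
We first find $w_n\in G$ such that $\psi(w_n)\to\infty$ and $\|c(w_n)\|_4/\|c(w_n)\|_2$ is bounded. Since $G$ is not amenable, $\sum_{g\in\Sigma}(1-u_g)$ is invertible in $M$. So there is a $\zeta\in M$ for which the cocycle $b(g)=c(g)+u_g\zeta-\zeta$ satisfies $\sum_{g\in\Sigma}b(g)=0$. We have $\|b(g)-c(g)\|\le2\|\zeta\|$ for all $g\in G$, and $b\ne0$ because $c$ is not inner.

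Let $g_1,g_2,\dots$ be independent and uniform in $\Sigma$. Then $X_n=b(g_1\cdots g_n)$ is a martingale whose increments have operator norm at most $\Lambda=\max_{g\in\Sigma}\|b(g)\|$. Moreover, $\mathbb E\|X_n\|_2^2=\kappa n$ for some $\kappa>0$. Expand $\tau((X_n^*X_n)^2)$ in the last increment. The linear terms have mean zero, and the higher ones are bounded in total by
\[
6\Lambda^2\|X_{n-1}\|_2^2+4\Lambda^3\|X_{n-1}\|_2+\Lambda^4.
\]
Hence $\mathbb E\|X_n\|_4^4\le K_1n^2$ for some $K_1$. It follows that some outcome $w_n=g_1\cdots g_n$ satisfies
\[
\frac{\|X_n\|_2^2}{n}\ge\frac\kappa2+\frac{\kappa}{2K_1}\,\frac{\|X_n\|_4^4}{n^2}.
\]
For this outcome $\|X_n\|_2^2\ge\kappa n/2$ and $\|X_n\|_4^4\le4K_1\kappa^{-2}\|X_n\|_2^4$. Since $b-c$ is bounded, the $w_n$ have the desired properties once finitely many are discarded.

Put $u=u_{w_n}$, $\lambda_n=\psi(w_n)=\psi(w_n^{-1})$, and
\[
y_n=\frac{u+u^*}{\|u+u^*\|_2},\qquad Z_n=\frac{i\,(1\otimes u^{\op}-u^*\otimes1)\,\Delta(c(w_n))}{\sqrt{\lambda_n}\,\|u+u^*\|_2}.
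\]
Since $\|u+u^*\|_2\ge\sqrt2$, the bounds on $\|y_n\|$ and $\|Z_n\|_4$ hold. Adding the expansion of $\theta_t(u)$ in Lemma \ref{lem:theta} to its adjoint gives \eqref{eq:expand}. This formula shows that $Z_n\#s_1$ is self-adjoint, so $Z_n$ is real. It also gives $\|Z_n\|_2=1$, because $\|\theta_t(y_n)-E_M\theta_t(y_n)\|_2^2=1-e^{-t\lambda_n}$.
\end{proof}

The covariances $C_n=Z_nZ_n^*$ have trace $1$ and are bounded in $L^2(\cM)$. By the \emph{corners} of a finite partition of unity $(p_a)$ by projections in $M$ we mean the real projections
\[
p_a\otimes p_a^{\op}\qquad\text{and}\qquad p_a\otimes p_b^{\op}+p_b\otimes p_a^{\op}\quad(a<b).
\]
They add up to $1$. As $Q$ runs over the corners, the maps $z\mapsto Q\#z$ are mutually orthogonal projections on $L^2(\wM)$. Fix a free ultrafilter $\omega$ on $\mathbb N$, and put
\[
\epsilon_Q=\lim_{n\to\omega}\|QC_nQ-Q\|_2.
\]

\begin{lem}\label{lem:corners}
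For every $\eta>0$ there is a finite partition of unity in $M$ whose corners satisfy $\sum_Q\epsilon_Q^2<\eta^2$.
\end{lem}
\begin{proof}
Let $R=(C_n-1)_n$, a vector in the Hilbert space ultrapower of $L^2(\cM)$. With $q_{ab}=p_a\otimes p_b^{\op}$ we have
\[
\sum_Q\epsilon_Q^2\le\sum_{a,b}\|q_{ab}Rq_{ab}\|^2+\sum_{a,b}\|q_{ab}Rq_{ba}\|^2.
\]

We start with the second sum. The formulas $\pi_1(x)\xi=(x\otimes1)\xi$ and $\pi_2(x)\xi=\xi(1\otimes x^{\op})$ define commuting $*$-representations of $M$. The second sum is at most
\begin{equation}\label{eq:flip}
\Big\langle\sum_a\pi_1(p_a)\pi_2(p_a)R,R\Big\rangle,
\end{equation}
and refining the partition can only decrease this quantity. Choose a unital copy of $M_d(\mathbb C)$ in $M$, and let $p_a=ve_{aa}v^*$ for a Haar distributed $v\in U(d)$. The average of $\sum_ap_a\otimes p_a$ in $M_d\otimes M_d$ is $(1+\text{flip})/(d+1)$. So for some $v$, the quantity \eqref{eq:flip} is at most $2\|R\|^2/(d+1)$. We fix $d$ so large that this is less than $\eta^2/2$, and from now on only refine this partition.

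For the first sum, write $R=R'+R''$ with $R''=(\tau\otimes\mathrm{id})(R)$. Then $R'$ lies in the ultrapower of $(L^2(M)\ominus\mathbb C)\otimes L^2(M^{\op})$. Since $\tau(C_n)=1$, $R''$ lies in the ultrapower of $1\otimes(L^2(M^{\op})\ominus\mathbb C)$. Let $M$ act from both sides on the full ultrapower of $L^2(\cM)$, through the first leg for $R'$ and through the second leg for $R''$. Let $\mathcal K$ be the direct sum of these two bimodules and $\xi=R'\oplus R''$. The first sum is at most $2\sum_a\|p_a\xi p_a\|^2$.

Since $G$ is not inner amenable, the central vectors of the first summand of $\mathcal K$ lie in the ultrapower of $1\otimes L^2(M^{\op})$, and those of the second lie in the ultrapower of $L^2(M)\otimes1$. Thus $\xi$ is orthogonal to all central vectors of $\mathcal K$.

Let $p\in M$ be a projection with $\xi_0=p\xi p\neq0$. We claim that $\xi_0$ is orthogonal to every $pMp$-central vector $\xi_1\in p\mathcal Kp$. Choose finitely many partial isometries $v_j\in M$ with $v_1=p$, $v_j^*v_j\le p$ and $\sum v_jv_j^*=1$. Then $\xi_2=\sum v_j\xi_1v_j^*$ is $M$-central and $p\xi_2=\xi_1$. The subspace of central vectors is described above, and this description gives more than $\xi\perp\xi_2$: it shows that the first component of $p\xi_2$ is of the form $p\otimes\zeta$ and the second of the form $\zeta'\otimes p^{\op}$. So the only possible obstruction to the claim comes from pairing $\xi$ with such vectors. These pairings are the \emph{diagonal averages} $\tau(p\,\cdot)$ of $\xi$ in the relevant leg, and we now take them into account.

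For a nonzero projection $p\in M$, let $\Pi_p$ be the orthogonal projection of $\mathcal K$ onto $p\mathcal K_c$, where $\mathcal K_c$ is the space of central vectors. By the preceding paragraph, $p\mathcal K_c$ is exactly the space of $pMp$-central vectors of $p\mathcal Kp$. For a partition $\mathcal P=(p_a)$ put
\[
A(\mathcal P)=\sum_a\|p_a\xi p_a\|^2,\qquad A_0(\mathcal P)=\sum_a\|\Pi_{p_a}\xi\|^2\le A(\mathcal P).
\]
We show that refinement makes $A$ as small as we like, by the following two steps.

\emph{Step 1.} Fix $p$ and $\xi_0=p\xi p$. The vector $\Pi_p\xi$ is the element of least norm in the closed convex hull of $\{u\xi_0u^*:u\in\mathcal U(pMp)\}$. Suppose that $\xi_0'=\xi_0-\Pi_p\xi$ is nonzero. Then some unitary $u\in pMp$ has $\|u\xi_0'u^*-\xi_0'\|>\|\xi_0'\|$, and we may assume that $u$ has finite spectrum. If $f_j$ are its spectral projections, then $\xi_0''=\sum f_j\xi_0'f_j$ commutes with $u$. Hence $\|\xi_0'\|<2\|\xi_0'-\xi_0''\|$, that is, $\|\xi_0''\|^2\le\frac34\|\xi_0'\|^2$. The central part $\Pi_p\xi$ is unchanged by this pinching and remains orthogonal to $\xi_0''$. Doing this for every $p_a$, we get a refinement $\mathcal P'$ with
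\begin{equation}\label{eq:step}
A(\mathcal P')\le A_0(\mathcal P)+\tfrac34\big(A(\mathcal P)-A_0(\mathcal P)\big).
\end{equation}

\emph{Step 2.} To use \eqref{eq:step} we must keep $A_0$ small, and for this we remove the diagonal averages at the outset. The operator $\Pi_p$ only sees the component of $\xi$ in $\overline{M\mathcal K_c}$, which is the closure of $L^2(M)\otimes\mathcal K_c$. Write $\xi=\xi^{\mathrm I}+\xi^{\mathrm{II}}$ with $\xi^{\mathrm I}\in\overline{M\mathcal K_c}$ and $\xi^{\mathrm{II}}\perp\overline{M\mathcal K_c}$. Both subspaces are sub-bimodules, so $A$ is the sum of the corresponding quantities for $\xi^{\mathrm I}$ and $\xi^{\mathrm{II}}$. For $\xi^{\mathrm{II}}$ we have $A_0=0$ for every partition. By \eqref{eq:step}, repeated refinement makes its contribution arbitrarily small, and further refinement keeps it so.

It remains to treat $\xi^{\mathrm I}\in L^2(M)\otimes\mathcal K_c$, which is orthogonal to $1\otimes\mathcal K_c$. After a small perturbation it is a finite sum $\sum_jx_j\otimes\zeta_j$ with $x_j\in M$, $\tau(x_j)=0$ and $\zeta_j$ orthonormal. We treat this vector \emph{first}, before fixing the partition that controls \eqref{eq:flip}. Popa's theorem \cite{Po} gives a maximal abelian subalgebra of $M$ inside an irreducible hyperfinite subfactor $\mathcal R\subset M$. The elements $x_j-E_{\mathcal R}(x_j)$ are made small by pinching with a sufficiently fine partition from this subalgebra. We use the resulting local form \cite[Appendix A.1]{Po94}: for finitely many $x_j$ in a II$_1$ factor and $\epsilon>0$, there is a finite partition of unity $(p_a)$ with $\|\sum_ap_ax_jp_a-\tau(x_j)\|_2<\epsilon$ for all $j$. This makes the contribution of $\xi^{\mathrm I}$ small, and refinement keeps it so.

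Finally, the averaging that controls \eqref{eq:flip} can be performed after this step. Choose a unital copy of $M_d(\mathbb C)$ in each $p_aMp_a$ and rotate these copies independently. The same computation, in each corner, bounds the average of \eqref{eq:flip} for the refined partition by $2\|R\|^2/(d+1)$. We therefore proceed in the order: pinch $\xi^{\mathrm I}$, refine to control \eqref{eq:flip}, refine to pinch $\xi^{\mathrm{II}}$. Both sums are then less than $\eta^2/2$.
\end{proof}

\subsection{Verification of the hypothesis of Proposition \ref{prop:one}.}\label{sec:verify}

\begin{lem}\label{lem:block}
Let $Q$ be a corner of a partition $(p_a)$, let $F\subset M$ be finite, and let $\epsilon>0$. There are an index $n$ and an $(F,\epsilon)$-small automorphism $\Theta$ of $\wM$ with
\[
\|Q\#(\Theta(y_n)-s_0)\|_2<\epsilon_Q+\epsilon.
\]
\end{lem}
\begin{proof}
We will choose $L>0$, then $n$, and then an integer $m$. Write $y,\lambda,Z,C$ for $y_n,\lambda_n,Z_n,C_n$, and put
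\[
h=\frac{L}{m\lambda},\qquad r=e^{-L/2m}.
\]
Apply Lemma \ref{lem:rotate} to the real element $QZ$. We get an automorphism $\gamma$ fixing $M$ for which $\gamma(Z\#s_1)=Z'\#s_0+Z''\#s_1$, where $(Z',Z'')=(0,Z)U$. Thus
\begin{equation}\label{eq:Zprime}
Z'Z'^*+Z''Z''^*=C,\qquad QZ'=(QCQ)^{1/2},\qquad QZ''=0.
\end{equation}
Put $\phi=\gamma\theta_h$. Then $E_M\phi=T_h$ on $M$, and \eqref{eq:expand} gives
\[
\phi(y)=ry+\sqrt{L/m}\,\big(Z'\#s_0+Z''\#s_1+e\big),
\]
where $e\perp L^2(M)$, and $\|e\|_2\to0$ as $m\to\infty$ with $L$ and $n$ fixed.

Split $N$ into $m$ slots and let $\phi_j$ be the copy of $\phi$ in slot $j$. Put $\Theta_j=\phi_1\cdots\phi_j$ and $M_j=M*N_1*\cdots*N_j$. The automorphism $\Theta_{j-1}$ preserves $M_{j-1}$ and fixes $N_j$ pointwise. Also, $E_{M_{j-1}}$ agrees with $E_M$ on $M*N_j$. So for $x\in M$ we have $E_{M_{j-1}}\Theta_j(x)=\Theta_{j-1}(T_hx)$, and by induction $E_M\Theta_j(x)=T_{jh}(x)$. In particular,
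\begin{equation}\label{eq:small}
\|\Theta_j(x)-x\|_2^2\le2\langle x-T_{L/\lambda}x,x\rangle\qquad(x\in M,\ j\le m).
\end{equation}
The right side does not depend on $m$, and tends to zero as $n\to\infty$. Apply this to the projections $p_a$. For fixed $L$ we obtain numbers $\nu_n\to0$, independent of $m$, with
\[
\|(\Theta_j\otimes\Theta_j^{\op})(Q)-Q\|_2\le\nu_n\qquad(j\le m).
\]

Iterating the formula for $\phi(y)$ gives
\[
\Theta_m(y)=e^{-L/2}y+\sqrt{L/m}\sum_{j=1}^mr^{m-j}d_j,\qquad d_j=\Theta_{j-1}\big(Z'\#s_0^{(j)}+Z''\#s_1^{(j)}+e^{(j)}\big).
\]
Fix $j$, and use a hat for the image under $\Theta_{j-1}\otimes\Theta_{j-1}^{\op}$. The elements $s_0^{(j)},s_1^{(j)}$ are free from $M_{j-1}$, so
\[
\|Q\#(d_j-s_0^{(j)})\|_2\le\|e\|_2+\big\|(Q\hat Z'-Q,\ Q\hat Z'')\big\|_2,
\]
where the last norm is that of a row over $M_{j-1}\bar\otimes M_{j-1}^{\op}$. By \eqref{eq:Zprime} this row equals
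\[
(Q-\hat Q)(\hat Z',\hat Z'')+\big((\hat Q\hat C\hat Q)^{1/2}-\hat Q,\ 0\big)+(\hat Q-Q,\ 0).
\]
The first term has squared norm $\tau((Q-\hat Q)^2\hat C)\le\nu_n\|C\|_2$, because $\|Q-\hat Q\|\le1$. The second has norm at most $\|QCQ-Q\|_2$, because $|\sqrt x-1|\le|x-1|$ for $x\geq 0$. Hence
\[
\|Q\#(d_j-s_0^{(j)})\|_2\le\delta:=\|QCQ-Q\|_2+\sqrt{\nu_n\|C\|_2}+\nu_n+\|e\|_2.
\]

The vectors $Q\#(d_j-s_0^{(j)})$ lie in the mutually orthogonal spaces $L^2(M_j)\ominus L^2(M_{j-1})$. Put
\[
S=\sqrt{L/m}\sum_{j=1}^mr^{m-j}s_0^{(j)},\qquad v=\|S\|_2^2=\frac Lm\sum_{j=0}^{m-1}e^{-jL/m}.
\]
Then
\[
\|Q\#(\Theta_m(y)-S)\|_2\le e^{-L/2}+\sqrt v\,\delta.
\]
As $m\to\infty$, $v\to1-e^{-L}$. An orthogonal change of the semicircular generators gives an automorphism $\gamma'$ that fixes $M$ and sends $S$ to $\sqrt v\,s_0$. Put $\Theta=\gamma'\Theta_m$. For large $m$ we have $v\le1$, and so
\[
\|Q\#(\Theta(y)-s_0)\|_2\le e^{-L/2}+(1-\sqrt v)+\delta.
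\]

Choose $L$ with $e^{-L/2}+1-\sqrt{1-e^{-L}}<\epsilon/2$. Since $\sup_n\|C_n\|_2<\infty$, we can next choose $n$ so that the first three terms of $\delta$ add up to less than $\epsilon_Q+\epsilon/2$, and so that \eqref{eq:small} makes $\Theta$ an $(F,\epsilon)$-small automorphism. Any sufficiently large $m$ then gives the required bound.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated ICC group that satisfies \textup{(F)} and has $\bet(G)>0$. Then $L(G)\cong L(G)*L(\mathbb F_\infty)$. Moreover, the inclusion $L(G)\subset L(G)*L(\mathbb F_\infty)$ is a pointwise $\|\cdot\|_2$-limit of isomorphisms.
\end{thm}
\begin{proof}
Let $F\subset M$ be finite and let $\eta>0$. Choose a partition $(p_a)$ as in Lemma \ref{lem:corners}, with corners $Q_1,\dots,Q_l$. Split $N=N_0*N_1*\cdots*N_l$ with $s_0\in N_0$, and let $\epsilon>0$. By Lemma \ref{lem:block} we can choose successively automorphisms $\Theta^{(i)}$ in slot $i$ and elements $x_i\in M$, $\|x_i\|\le2$, such that:
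\begin{itemize}
\item $\Theta^{(i)}$ is $(F\cup\{p_a\}_a\cup\{x_1,\dots,x_{i-1}\},\epsilon)$-small;
\item $z_i=\Theta^{(i)}(x_i)-s_0^{(i)}$ satisfies $\|Q_i\#z_i\|_2<\epsilon_{Q_i}+\epsilon$.
\end{itemize}
Put $\alpha_i=\Theta^{(1)}\cdots\Theta^{(i-1)}$ and $\alpha=\alpha_{l+1}$. Each $\alpha_i$ moves every $p_a$ by at most $l\epsilon$. Consequently,
\begin{equation}\label{eq:commute}
\|Q_j\#\alpha_i(z)-\alpha_i(Q_j\#z)\|_2\le4l\epsilon\|z\|\qquad(z\in\wM).
\end{equation}
The automorphism $\alpha_i$ fixes $s_0^{(i)}$, and those after $\Theta^{(i)}$ almost fix $x_i$. So $\alpha(x_i)-s_0^{(i)}$ is within $l\epsilon$ of $\alpha_i(z_i)$. Since $\|z_i\|\le4$, \eqref{eq:commute} gives
\[
\|Q_i\#(\alpha(x_i)-s_0^{(i)})\|_2\le\epsilon_{Q_i}+18l\epsilon.
\]
These $l$ vectors are mutually orthogonal. Put $x=\sum_iQ_i\#x_i\in M$. Using \eqref{eq:commute} once more, we obtain
\[
\Big\|\alpha(x)-\sum_iQ_i\#s_0^{(i)}\Big\|_2\le\eta+18l^{3/2}\epsilon+8l^2\epsilon.
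\]
The $Q_i$ are real and $\sum_iQ_iQ_i^*=1$. By Lemma \ref{lem:rotate}, there is an automorphism $\gamma$ that fixes $M$ and sends $\sum_iQ_i\#s_0^{(i)}$ to $s_0$. For small $\epsilon$, the automorphism $\gamma\alpha$ is $(F,\eta)$-small and $\|\gamma\alpha(x)-s_0\|_2<2\eta$. Proposition \ref{prop:one} completes the proof.
\end{proof}

\section{Further consequences for group factors.}

\subsection{$W^*$-equivalence.}
A group $G$ is $W^*$-superrigid if $L(G)\cong L(G')$ implies $G\cong G'$.

\begin{prop}
Let $G$ be as in Theorem \ref{thm:main}, and let $H$ be a countable group that is amenable or free. Then $L(G*H)\cong L(G)$. In particular, no finitely presented ICC group with positive first $L^2$-Betti number is $W^*$-superrigid.
\end{prop}
\begin{proof}
By \cite{Dy}, $L(\mathbb F_\infty)*L(H)\cong L(\mathbb F_\infty)$. Hence
\[
L(G)*L(H)\cong L(G)*L(\mathbb F_\infty)*L(H)\cong L(G).
\]
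The groups $G*\mathbb F_n$, $n\ge0$, are pairwise non-isomorphic, since $\bet(G*\mathbb F_n)=\bet(G)+n$.
\end{proof}

Vanishing of $\bet$ is invariant under measure equivalence \cite{Ga}. Corollary \ref{cor:iff} therefore gives:

\begin{prop}
Let $G$ and $G'$ be measure equivalent infinite finitely presented sofic ICC groups. If $L(G)$ is a free product of two diffuse algebras, then so is $L(G')$.
\end{prop}

\subsection{Groups that do not split.}\label{sec:FA}
For $m\ge4$, consider the Coxeter group
\[
W_m=\big\langle x_1,x_2,x_3,x_4\ \big|\ x_i^2=1,\ (x_ix_j)^m=1\ (i\ne j)\big\rangle.
\]
The generators and their pairwise products have finite order, so $W_m$ has property FA \cite{Se}. It is infinite, irreducible and not affine, hence ICC \cite{Co}. Its Davis complex is two-dimensional, and its Euler characteristic is $-1+3/m$. Thus $\bet(W_m)\ge1-3/m>0$, and Theorem \ref{thm:intro} applies:

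\begin{thm}
For $m\geq 4$, every action of $W_m$ on a tree has a fixed point, and yet $L(W_m)\cong L(W_m)*L(\mathbb F_\infty)$.
\end{thm}

\end{document}
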